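\documentclass{amsart}
\usepackage{mathrsfs,amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
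\newcommand{\sN}{\mathscr{N}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Ch}{\mathrm{Ch}}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Stable pairs and membranes in $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the equivariant $K$-theoretic stable pair series of any smooth quasi-projective threefold is rational, with the functional equation and the poles predicted by Nekrasov and Okounkov. The series is the localization of a coherent sheaf on a space of cycles in the associated Calabi-Yau fivefold, which we construct using Hecke operators along divisors.
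\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
Nekrasov and Okounkov conjectured in \cite{NO} that the $K$-theoretic count of stable pairs on a threefold $X$ is the equivariant localization of a count of membranes in a Calabi-Yau fivefold $Z$. The variable $q$ recording Euler characteristics becomes an equivariant parameter on $Z$. The count should therefore be a rational function of $q$, with poles only where invariant curves escape to infinity in $Z$ (see also \cite[Conjecture B]{HS}).

We prove these predictions for every smooth quasi-projective threefold, by constructing a coherent sheaf that plays the part of the membranes.

\subsection{}
We work over $\bC$. Let $X$ be a smooth connected quasi-projective threefold with an action of a torus $T$, possibly trivial. Let $L_1,L_2$ be equivariant line bundles with $L_1\otimes L_2\simeq K_X$, and $Z$ the total space of $L_1\oplus L_2$. The torus $\bT=T\times\bC^*_q$ acts on $Z$, where $q$ scales $L_1$ by $q$ and $L_2$ by $q^{-1}$.

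Fix a curve class $\beta\neq 0$. Cycles are effective and have compact support. Let $\Chow(X)$ be the Chow variety of cycles of class $\beta$, and $P_n$ the moduli space of stable pairs $\cO_X\to F$ of class $\beta$ with $\chi(F)=n$ (\cite{PT}). Denote the cycle map by $\pi$, and let
\[
\ZZ_{L_1,L_2}(q)=\sum_n(-q)^n\,\pi_*\bigl(\cO^\vir_{P_n}\otimes K^\vir\otimes\det R\Gamma(F\otimes L_1)\bigr)
\]
in $K_0^T(\Chow(X))((q))$. Here $K_0$ is the Grothendieck group of coherent sheaves and $\cO^\vir$ is the virtual structure sheaf (\cite{Qu}). This is the series of \cite{NO} up to a twist coming from the Chow variety, which removes the need for square roots. See Subsection \ref{ss:NO}.

\begin{thm}\label{thm:A}
For any $X,T,L_1,L_2,\beta$ as above, the following hold.
\begin{enumerate}
\item There is a product $f$ of factors $1-q^kw$, with $k>0$ and $w$ a character of $T$, such that $f\cdot\ZZ_{L_1,L_2}$ is a Laurent polynomial in $q$.
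\item As rational functions,
\[
\ZZ_{L_1,L_2}(q)=(-q)^{-K_X\cdot\beta}\,\ZZ_{L_2,L_1}(q^{-1}).
\]
\item Let $g\in\bT$. If every $g$-invariant cycle of class $\beta$ on $Z$ lies in $X$, then $f$ can be chosen with $f(g)\ne0$.
\item If every cycle of class $\beta$ on $Z$ lies in $X$, then $\ZZ_{L_1,L_2}$ is a Laurent polynomial in $q$.
\end{enumerate}
\end{thm}

For instance, (4) applies when $L_1$ and $L_2$ are negative on compact curves. Parts (1) and (2) also hold with descendents (Theorem \ref{thm:desc}).

Let $Y_i\subset Z$ be the total space of $L_i$. Let $\Omega$ be the set of pairs $(c_1,c_2)$ of cycles on $Y_1$ and $Y_2$ with the same pushforward in $\Chow(X)$. Chow coordinates embed $\Omega$ in a $\bT$-equivariant vector bundle $\bE$ over $\Chow(X)$. Theorem \ref{thm:A} comes from the following result.

\begin{thm}\label{thm:B}
There is a $\bZ/2$-graded $\bT$-equivariant coherent sheaf $\sM$ on a thickening of $\bE$, with support in $\Omega$, such that $\ZZ_{L_1,L_2}(q)$ is the expansion at $q=0$ of the localization of $[\sM]$ to the zero section.
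\end{thm}

\begin{rmk}
This is not the whole conjecture of \cite{NO}. The sheaf $\sM$ stands for the image of the membrane contribution under the map $\Chow(Z)\to\Omega$ given by the two projections. We do not construct a moduli space of membranes, nor do we compare different $\bC^*$ actions on one fivefold.
\end{rmk}

\subsection{}
In cohomology, rationality was proved for Calabi-Yau threefolds in \cite{Br,To1}, for toric threefolds in \cite{PP}, and for primary insertions when $-K_X$ is nef in \cite{Pa}. Descendents are treated in \cite{AJ,KM} when $-K_X$ is positive on every effective summand of $\beta$. In equivariant $K$-theory, see \cite{Ok,Sm,KOO} for local curves and vertices.

The positivity in \cite{AJ,KM} is needed because wall-crossing passes through moduli of one dimensional sheaves. These have no virtual class when $\Ext^3(F,F)$ is uncontrolled. We use dualizing complexes instead, which exist on any derived stack.

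\subsection{}
The mechanism can be seen on a rigid smooth curve $C$. Pairs supported on $C$ form its symmetric products, and up to a monomial their count is the character of
\[
\Sym\bigl(q\,H^\bullet(C,L_1)\oplus q\,H^\bullet(C,L_2)^\vee\bigr).
\]
(See \cite{Ok}.) This is the local cohomology, along $H^\bullet(C,L_2)$, of functions on the space $H^\bullet(C,L_1\oplus L_2)$ of lifts of $C$ to $Z$. Evaluating a section of $L_2$ at $x\in C$ corresponds to adding $x$ to a divisor, and evaluating a section of $L_1$ corresponds to removing it.

For an arbitrary cycle, we add and remove points along a surface $D\subset X$. The resulting operators act on the cohomology of a stack $\cP$ containing both the stable pairs and their derived duals. We show that a large enough Koszul complex of operators does not distinguish $\cP$ from either open substack. Pairs have $n$ bounded below and their duals have $n$ bounded above, so the Koszul complex is bounded. This gives a finitely generated module over the operators, which is $\sM$.

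The operators are modeled on the minuscule monopole operators of \cite{BFN} and their actions on quasimap spaces (\cite{BDGHK,BT}, and \cite{BFK} for the physical expectation). Related operators for curves on surfaces appear in \cite{Re,To2}. The stratification of $\cP$ and the use of duality follow \cite{Br,To1}. The weight argument is that of \cite{Te,HL1}, and proving commutativity by moving the modifications apart goes back to \cite{BD}.

\subsection{}
Section \ref{s1} introduces the stacks we need. In Section \ref{s2} we define the operators and prove the vanishing theorem. The sheaf $\sM$ is constructed in Section \ref{s3}, and Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{s4}.

\section{Preliminaries}\label{s1}

Choose an equivariant smooth projective compactification of $X$, extend $L_1$ to it, and put $L_2=K\otimes L_1^{-1}$. Then $\Chow(X)$ is an invariant open subset of the Chow variety of the compactification, and the construction of $\sM$ is local on the latter. So we assume $X$ is projective until Section \ref{s4}.

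\subsection{Dualizing complexes}
Stacks are derived Artin stacks, locally almost of finite type, and functors are derived. We use the functors $f^!$ and $f_*$ on ind-coherent sheaves, and their base change, from \cite{GR}. The dualizing complex of $\cY$ is $\omega_\cY$. It is locally bounded below, so it may be viewed as a quasi-coherent complex.

Write $\omega_f=f^!\cO$. If $f$ is quasi-smooth, then $\omega_f$ is invertible, commutes with base change, and $f^!=f^*\otimes\omega_f$. If $\cY$ is quasi-smooth, then $\omega_\cY$ restricts to $\det(\bL_\cY)[\rk\bL_\cY]$ on the classical truncation (\cite[Section 3.1]{HL1}). For a quasi-smooth scheme, $\sum(-1)^i[\pi_i\cO]$ is the virtual structure sheaf (\cite{CK,Kh}). Thus
\begin{equation}\label{eq:omega}
[\omega]=(-1)^{\rk\bL}\,\cO^\vir\otimes K^\vir .
\end{equation}

A \emph{cohomological correspondence} from $(\cY,\sG)$ to $(\cY',\sG')$ is a diagram of schematic finite type maps $\cY\xleftarrow{p}\cZ\xrightarrow{p'}\cY'$ with $p'$ proper, together with a map $\sG\to p_*p'^!\sG'$. It induces a map $R\Gamma(\cY,\sG)\to R\Gamma(\cY',\sG')$.

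\begin{lem}[{\cite[Volume II, Chapter 9, Section 5]{GR}}]\label{lem:fil}
Let $i\colon\cS\to\cY$ be a closed immersion with perfect normal complex $N$. The local cohomology of $\sG$ along $\cS$ has an exhaustive increasing filtration, functorial in $\sG$ and in $i$, with graded pieces
\[
i_*(i^!\sG\otimes\Sym^jN),\qquad j\ge0 .
\]
\end{lem}

This is the filtration by infinitesimal neighborhoods, and $i$ need not be quasi-smooth. Consider a cohomological correspondence for which $p'$ restricts to a map $\cS\times_\cY\cZ\to\cS'$. By functoriality it induces a filtered map on local cohomology. On graded pieces this is the restricted correspondence, tensored with the symmetric powers of $p^*N\to p'^*N'$.

If $B\bG_m$ acts on $\cY$, sheaves on $\cY$ decompose by weight. The complex $\omega_\cY$ has weight zero, and summands of nonzero weight have no cohomology.

\begin{lem}\label{lem:lin}
Let $g\colon\mathcal V\to\cY$ be the total space of a perfect complex $C$ of tor amplitude $[-1,1]$. Then $g$ is quasi-smooth and $g_*g^*\sG=\sG\otimes\Sym(C^\vee)$. If $B\bG_m$ acts on $\cY$ and $C$ is of pure weight $1$ or $-1$, then every invertible sheaf on $\mathcal V$ is pulled back from $\cY$.
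\end{lem}

\begin{proof}
Locally $\mathcal V$ is the quotient of a derived zero locus in a vector bundle by a vector group, which gives the first statement. Let $z$ be the zero section and $\sA$ an invertible sheaf with $z^*\sA$ of weight $w$. The nonzero weights of $\Sym(C^\vee)$ all have the same sign. By the graded Nakayama lemma, the weight $w$ part of $g_*\sA$ maps isomorphically to $z^*\sA$, and the resulting map $g^*z^*\sA\to\sA$ is an isomorphism (cf.\ \cite[Section 1]{HL2}).
\end{proof}

\subsection{Determinants}
For a perfect complex $C$, put $\Det C=(\det C)[-\rk C]$. This is the graded determinant, which is additive in triangles compatibly with direct sums.

\begin{lem}\label{lem:det}
Let $\iota\colon D\to Y$ be an effective Cartier divisor in a smooth scheme. For a derived $Y$-scheme $Y'$ and a perfect complex $Q$ of rank zero on $D\times_YY'$, the line bundle $\det\iota_*Q$ has a trivialization. It is natural in $(Y',Q)$, and it is the obvious one where $Q$ vanishes.
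\end{lem}

\begin{proof}
Locally on $Y'$, the connective $K$-theory of $D\times_YY'$ is the group completion of vector bundles. So it suffices to give natural additive isomorphisms $\det\iota_*E\simeq\cO(\rk E\cdot D)$ for vector bundles $E$, extending the obvious ones off $D$. Let $\delta$ be a local equation of $D$. The sheaf $Y'\mapsto GL_r(\cO_{Y'}/\delta)$ is the quotient of $GL_r$ by the smooth $Y$-group scheme of matrices $a$ with $1+\delta a$ invertible. Hence finite collections of bundles $E$ are classified by colimits of smooth $Y$-schemes. On a smooth $Y$-scheme the required isomorphism exists and is unique, so it is natural and additive.
\end{proof}

\subsection{Complexes of rank one}
Let $\cP$ be the stack of perfect complexes $I$ on $X$, with a trivialization of $\det I$, such that
\begin{itemize}
\item $I$ has tor amplitude $[-1,1]$ and $\ch_2(I)=-\beta$;
\item $I$ is a line bundle outside a closed subset of dimension one.
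\end{itemize}
See \cite{TV,STV} for algebraicity. We have $\cP=\coprod\cP_n$, where $n=\chi(\cO_X)-\chi(I)$. The stack $\cP_n$ is in general neither quasi-compact nor quasi-smooth.

By the Auslander-Buchsbaum formula, $H^{-1}(I)=0$ and $H^0(I)$ is an ideal sheaf. Since $H^1(I)$ is torsion, $I$ has no negative self-extensions. The \emph{cycle} of $I$ is the sum of the $1$-cycles of $\cO_X/H^0(I)$ and $H^1(I)$.

The lower bound on the amplitude says that $\Ext^i(\cO_x,I)=0$ for all points $x$ and all $i\le1$. It follows that $I$ is canonically $\cO_X$ outside its cycle. It also follows that $I$ is the complex of a stable pair if and only if $H^1(I)$ has finite length. This condition defines an open substack $P=\coprod P_n$, whose derived structure gives the usual obstruction theory (\cite{PT,STV}). Each $P_n$ is projective and quasi-smooth of virtual dimension $-K_X\cdot\beta$, and it is empty for $n\ll0$.

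On $\cP$ we have the invertible sheaf
\[
\Lambda=\Det R\Gamma(L_1)\otimes\Det R\Gamma(I\otimes L_1)^{-1}.
\]
The involution $I\mapsto I^\vee$ of $\cP$ preserves cycles and sends $n$ to $-n-K_X\cdot\beta$. By Serre duality it replaces $L_1$ by $L_2$ in $\Lambda$, up to an even shift. Let $P^\vee$ be the image of $P$. It does not meet $\cP_n$ for $n\gg0$.

\subsection{Restriction to a divisor}\label{ss:div}
The multiplicities $m$ occurring in cycles of class $\beta$ are bounded. Choose $N_0\ge3$ such that, for all these $m$, the fiber of $(\bA^2)^m\to\Sym^m\bA^2$ over the origin is killed by the $N_0$-th power of its maximal ideal. Fix an equivariant line bundle $A$ such that $A$ and $A\otimes L_i^{-1}$ are very ample and their sections surject onto every $\cO_X/\mathfrak m_x^{N_0}$. Put
\[
W=H^0(A),\qquad W_i=H^0(A\otimes L_i^{-1}),\qquad d=A\cdot\beta .
\]
The divisor of $\delta\in W$ is $D_\delta$. A divisor $D\in|A|$ is \emph{admissible} for a cycle $c$ if $D\cap c$ is finite and lies in the smooth locus $D^\circ$. For fixed $c$ this fails in codimension at least two. Two divisors are \emph{separated} if they have no common point on $c$.

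Let $\fX=\fX_d$ be the stack of perfect complexes $J$ on $D$ with trivialized determinant, tor amplitude $[-1,1]$ and $c_2=d$, which are line bundles outside a finite subset of $D^\circ$. Where $D$ is admissible, restriction gives a map $\res\colon\cP\to\fX$.

\begin{lem}\label{lem:X}
The stack $\fX$ is classical, reduced and quasi-smooth, with good moduli space $\Sym^dD^\circ$. The stack of sheaves of length $k$ on $D^\circ$ is quasi-smooth, and its truncation has good moduli space $\Sym^kD^\circ$.
\end{lem}

\begin{proof}
Outside its finite support, $J$ is canonically trivial. So it can be transported along \'etale maps that are injective on the support, and disjoint parts of the support deform independently. This reduces us to $\bA^2\subset\bP^2$. There the truncation of $\fX$ is the quotient of the scheme $\{[B_1,B_2]+ij=0\}$ by $GL_d$ (\cite[Section 5]{BFG}). By \cite{GG}, this scheme is a reduced complete intersection of dimension $d^2+2d$, and both it and the commuting scheme have affine quotient $\Sym^d\bA^2$. The tangent complex $\RHom(J,J)_0[1]$ has amplitude $[-1,1]$ and rank $2d$. So $\fX$ is quasi-smooth of the expected dimension, hence classical.
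\end{proof}

A line bundle $M$ on $D$ with a section $y$ induces a line bundle $M^{(k)}$ on $\Sym^kD$ with a section $y^{(k)}$. For $\ell,\ell'\in W$ we write $\Nm_D(\ell/\ell')=\ell^{(d)}/\ell'^{(d)}$. By polarization, these functions generate the local rings of $\Sym^dD$.

\subsection{Chow forms}\label{ss:chow}
Let $\Pi$ be the projective space of forms of bidegree $(d,d)$ on $W\times W$. The Chow form $\Ch_c$ embeds $\Chow(X)$ in $\Pi$, and $\Ch_c(\delta,\ell)/\Ch_c(\delta,\ell')$ is the value of $\Nm_{D_\delta}(\ell/\ell')$ at $c\cdot D_\delta$. We need local lifts of the cycle map to the derived stack $\cP$.

Let $K(\delta,\ell)$ be the Koszul complex of $\delta,\ell\in W$, and
\[
\langle\delta,\ell\rangle=\det R\Gamma(K(\delta,\ell))\otimes\det R\Gamma(I\otimes K(\delta,\ell))^{-1}.
\]
Additivity gives isomorphisms $\langle\delta,\ell\rangle\simeq\langle\delta,\ell'\rangle$ depending only on $I|_{D_\delta}$, and similarly in the other variable. The line $\langle\delta,\ell\rangle$ is trivialized where $D_\delta\cap D_\ell$ misses the cycle. If $D_\delta$ is admissible, this trivialization extends to a section, because on the reduced stack $\fX$ the trivializations for $\ell$ and $\ell'$ have ratio $\Nm_{D_\delta}(\ell/\ell')$.

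Fix $(\delta_0,\ell_0)$ with $\Ch_c(\delta_0,\ell_0)\neq0$. The isomorphisms
\[
\langle\delta,\ell\rangle\simeq\langle\delta,\ell_0\rangle\simeq\langle\delta_0,\ell_0\rangle\simeq\cO
\]
turn the section into a function $u(\delta,\ell)$ on $\cP$, defined near the complexes with cycle $c$. It is homogeneous of bidegree $(d,d)$ and depends only on $I$ near $D_\delta\cup D_{\ell_0}$. Its value at a point is $\Ch(\delta,\ell)/\Ch(\delta_0,\ell_0)$, by the determinantal formula for the Chow form (\cite{KnM}).

A \emph{chart} is a collection $(\delta_i,\ell_i)$, $0\le i\le\dim\Pi$, with $(\delta_0,\ell_0)$ as above and each $D_{\delta_i}$ admissible, such that evaluation at these pairs gives homogeneous coordinates on $\Pi$. Its \emph{divisors} are the $D_{\delta_i}$ and $D_{\ell_0}$. A general collection is a chart, and the functions $u(\delta_i,\ell_i)$ lift the cycle map. In particular the cycle map is a morphism on the reduced stack underlying $\cP$.

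\subsection{Bases}
A \emph{base} is a scheme $V$ \'etale over $\Pi\times S$, where $S$ is smooth. The cycle map determines a stack $\cP_V$ \'etale over $\cP\times S$. Divisors and charts may depend on the point of $S$, and conditions on them are imposed at all points of $V$ over $\Chow(X)$. We shrink $V$ freely, take dualizing complexes relative to $S$, and drop $V$ and $S$ from the notation.

For an open substack $\cU\subset\cP$, let $\HH(\cU)$ be the graded sheaf of complexes of vector spaces on $V$ whose part of \emph{weight} $n$ is
\[
V'\longmapsto R\Gamma\bigl((\cU\cap\cP_n)_{V'},\,\omega\otimes\Lambda\bigr).
\]
Denote the sum of its cohomology sheaves by $\sH(\cU)$. A chart gives a map $\cP_V\to V$, hence an $\cO_V$-module structure on $\HH(\cU)$. For this structure the weight spaces of $\sH(P)$ and $\sH(P^\vee)$ are coherent.

We will use two facts about the pullback of a quasi-coherent sheaf along a smooth map. A section vanishing on a fiberwise dense open subset is zero. A section defined outside a closed subset of fiberwise codimension at least two extends uniquely (Hartogs).

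\section{Hecke Operators}\label{s2}

\subsection{Hecke correspondences}
Let $\iota\colon D\to X$ be admissible and $1\le k\le d$. Let $\fX^-$ and $\fX^+$ be the stacks of triangles
\[
Q[-1]\to J\to J_1\qquad\text{and}\qquad J_1\to J\to Q[-1]
\]
respectively, where $J\in\fX$, $Q$ is a sheaf of length $k$ on $D^\circ$, and $J_1$ has tor amplitude $[-1,1]$. The maps $p_\pm\colon\fX^\pm\to\fX$ are projective. Indeed, the truncation of $\fX^+$ is a Quot scheme of $H^1(J)$, and duality exchanges $\fX^+$ and $\fX^-$.

Let $\fX^0$ be the stack of pairs $(Q,J_1)$ with an isomorphism $\det J_1\simeq\det Q$. After twisting $J_1$, it is the product of $\fX_{d-k}$ and the stack of sheaves of length $k$. Both $\fX^\pm$ are total spaces over $\fX^0$, of the complexes $\RHom(Q,J_1)[2]$ and $\RHom(J_1,Q)$. These have amplitude $[-1,1]$, so $\fX^\pm$ are quasi-smooth.

Given $I'\in\cP_{n+k}$ and a triangle $J_1\to I'|_D\to Q(D)[-1]$ in $\fX^+$, define $I$ by
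\begin{equation}\label{eq:hecke}
I\to I'\to\iota_*Q(D)[-1].
\end{equation}
There is a triangle $Q[-1]\to I|_D\to J_1$, and Lemma \ref{lem:det} trivializes $\det I$, so $I\in\cP_n$. Conversely, $I'(-D)$ is the fiber of $I\to\iota_*J_1$. We obtain a stack
\[
\Hk=\cP_n\times_\fX\fX^-=\cP_{n+k}\times_\fX\fX^+ ,
\]
whose proper projections to $\cP_n$ and $\cP_{n+k}$ we again denote by $p_-$ and $p_+$. The complexes $I$ and $I'$, with their determinants, agree outside the support of $Q$, which lies on the cycle. So the correspondence preserves the cycle, and the open substacks $P$ and $P^\vee$.

\subsection{The operators}
Put $\lambda=\Det R\Gamma(Q(D)\otimes L_1)$, so that $p_+^*\Lambda=p_-^*\Lambda\otimes\lambda$ on $\Hk$. Write $\Sym^{k,d-k}$ for $\Sym^kD^\circ\times\Sym^{d-k}D^\circ$.

\begin{lem}\label{lem:N}
The invertible sheaf $\omega_{p_-}\otimes\lambda[2k]$ on $\fX^-$ is the pullback of a line bundle $\sN$ on $\fX^0$. On the truncation, $\sN$ is canonically the pullback of $(L_2^{-1})^{(k)}$ from $\Sym^{k,d-k}$.
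\end{lem}

\begin{proof}
The tangent complex of $p_-$ is $\RHom(Q,J_1)[1]$, of rank $-k$. So our sheaf sits in degree zero, and it comes from $\fX^0$ by Lemma \ref{lem:lin}. On the truncation
\[
\sN\simeq\det\RHom(Q,J_1)\otimes\det R\Gamma(Q(D)\otimes L_1).
\]
At a closed point, $J_1=\cO\oplus Q_1[-1]$ with $Q,Q_1$ semisimple. The stabilizer acts trivially on $\sN$, by Serre duality and because $\chi(\cO_x,\cO_x)=0$. So $\sN$ descends to $\Sym^{k,d-k}$ (\cite[Theorem 10.3]{Al}). If $k=d=1$, it descends to $K_D^{-1}\otimes L_1(D)=L_2^{-1}$. Where all $d$ points are distinct, we take the product of these identifications. This extends over the complement, which has codimension two in the normal variety $\Sym^{k,d-k}$.
\end{proof}

Let $Y\to\Sym^dD^\circ$ be \'etale with $Y$ affine, and suppose the map $c\mapsto c\cdot D$ is lifted to $Y$ over our base $V$. Let $\nu$ be a section of $(L_2^{-1})^{(k)}$ on the pullback of $\Sym^{k,d-k}$ to $Y$. Over $Y$ the stack $\fX^0$ is cohomologically affine, so $\nu$ lifts to a section of $\sN$, uniquely up to homotopy. Choose a lift, and consider
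\[
\psi\colon\ \omega_\fX\longrightarrow p_{-*}p_-^*\omega_\fX\xrightarrow{\ \nu\ }p_{-*}(\omega_{\fX^-}\otimes\lambda)[2k].
\]

\begin{defn}
The \emph{operator} of weight $k$ attached to $(D,\nu)$ is the cohomological correspondence
\[
\theta_\nu=\res^!(\psi)\otimes\Lambda\colon\ \omega_{\cP_n}\otimes\Lambda\longrightarrow p_{-*}\,p_+^!(\omega_{\cP_{n+k}}\otimes\Lambda)[2k].
\]
It is \emph{nondegenerate} if $\nu$ vanishes nowhere. Operators of weight $-k$ are defined by exchanging $L_1$ and $L_2$ and conjugating by $I\mapsto I^\vee$. They are attached to sections of $(L_1^{-1})^{(k)}$.
\end{defn}

Operators act on $\HH(\cP)$, $\HH(P)$ and $\HH(P^\vee)$. They commute with base change in $S$, and they are linear in $\nu$ over the functions on $Y$. We regard multiplication by such a function as an operator of weight zero.

An operator of weight $k>0$ has cohomological degree $2k$. An operator of weight $-k$ has degree zero, since $\omega_{p_+}\otimes\lambda^{-1}$ sits in degree zero. Define the \emph{level} of a class of degree $j$ and weight $n$ to be $j-n$. Then an operator of weight $\pm k$ raises the level by $k$.

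\subsection{Commutativity}
A finite set $\Sigma$ of operators of nonzero weights is \emph{separated} if their divisors are pairwise separated.

\begin{prop}\label{prop:comm}
\begin{enumerate}
\item A separated set $\Sigma$ acts by homotopy coherently commuting maps. Thus $\HH(\cP)$, $\HH(P)$, $\HH(P^\vee)$ are graded dg modules over the polynomial ring $\bC[\Sigma]$, compatibly with restriction and with inclusions of sets $\Sigma$. Given a chart whose divisors are separated from those of $\Sigma$, they are modules over $\cO_V[\Sigma]$.
\item Suppose that over $Y$ the $0$-cycle splits into two disjoint parts. Let $\nu',\nu''$ be sections as above for the two parts, of weights $k',k''\ge0$. Then $\theta_{\nu'\boxtimes\nu''}=\theta_{\nu'}\theta_{\nu''}$, where each section is extended by zero to the other components. The same holds for $k',k''\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
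(1) Modifications of a complex along disjoint closed subsets glue. So a chain of modifications along the divisors of $\Sigma$, taken in any order, is the same as one chain for each divisor. The stacks of such collections of chains define an action of $\bN^\Sigma$ on $\cP$ by correspondences. Restriction to one divisor is unchanged by modifications along the others, and the isomorphisms $p_+^*\Lambda=p_-^*\Lambda\otimes\lambda$ are compatible by additivity of $\Det$. The maps $\psi$ live on different factors of the product of the stacks $\fX$, so their exterior product is a commutative cube. Its pullback makes our action one by cohomological correspondences. The map to $V$ given by the chart depends only on $I$ near the divisors of the chart, so it is invariant.

(2) Over $Y$, the stack $\fX$ and the components of $\fX^\pm$ are products over the two parts. So are the unit map in $\psi$ and, by construction, the isomorphism of Lemma \ref{lem:N}. Both sides are therefore the diagonal of the square constructed as in (1).
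\end{proof}

For a $\bC[\Sigma]$-module $C$, we write $C/\Sigma$ for the iterated cone of the operators.

\subsection{A vanishing theorem}
Let $e\ge0$ be the maximum of $L_i\cdot\beta_1$, over $i=1,2$ and all decompositions $\beta=\beta_1+\beta_2$ into effective or zero classes. A separated set $\Sigma$ is \emph{sufficient} if it has more than $e$ nondegenerate members of each weight $\pm1,\dots,\pm d$. Write $\Sigma=\Sigma_+\sqcup\Sigma_-$ according to the sign of the weight. General divisors give sufficient sets near any point, separated from any finite list of admissible divisors.

\begin{thm}\label{thm:van}
If $\Sigma$ is sufficient, the restriction maps
\[
\HH(\cP)/\Sigma_+\to\HH(P)/\Sigma_+,\qquad\HH(\cP)/\Sigma_-\to\HH(P^\vee)/\Sigma_-
\]
are isomorphisms.
\end{thm}

\begin{proof}
By duality it suffices to treat the first map.

Step 1: We stratify $\cP$. For $I\in\cP_n$, let $F_1$ be the quotient of $H^1(I)$ by its maximal subsheaf of finite length. There is a triangle
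\begin{equation}\label{eq:tri}
I_2\to I\to F_1[-1]
\end{equation}
in which $I_2$ is a stable pair. Conversely, any such extension of class $\beta$, with $F_1$ pure of dimension one, lies in $\cP$. Define the \emph{type} of $I$ to be
\[
(a,b)=\bigl(A\cdot[F_1],\ \chi(\cO_X)-\chi(I_2)\bigr),
\]
and order types lexicographically. The Hilbert polynomial of $F_1$ is $at+n-b$.

Only finitely many types occur in a quasi-compact family. If $H^1(I)$ has a quotient with Hilbert polynomial $at+n-b$, then $I$ has type at least $(a,b)$. Since Quot schemes are proper, the locus $\cP^{\le(a,b)}$ is open. Over this locus, the Quot scheme of $H^1(I)$ with polynomial $at+n-b$ is proper, injective and unramified, the last because $F_1$ is pure. It is the truncation of the stack $\cS_n$ of triangles \eqref{eq:tri} of type $(a,b)$. So $\cS_n\to\cP_n^{\le(a,b)}$ is a closed immersion. Its normal complex is $\RHom(I_2,F_1)$.

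Let $\cC$ be the stack of pairs $(F_1,I_2)$ of this type, with an isomorphism $\det I_2\simeq\det F_1$. Then $\cS_n$ is the total space over $\cC$ of
\[
\RHom(F_1,I_2)[2]=\RHom(I_2,F_1\otimes K_X)^\vee[-1].
\]
For any line bundle $M$, the complex $\RHom(I_2,F_1\otimes M)$ has amplitude $[0,2]$, because $F_1$ is pure of dimension one and $H^1(I_2)$ has finite length. So Lemma \ref{lem:lin} applies to $\cS_n\to\cC$, with $\bG_m$ scaling $F_1$.

A modification \eqref{eq:hecke} gives an exact sequence
\[
0\to H^1(I)\to H^1(I')\to Q(D)\to0 .
\]
It preserves $a$ and does not decrease $b$. Hence $p_+^{-1}\cP^{\le(a,b)}\subset p_-^{-1}\cP^{\le(a,b)}$, and $\Sigma_+$ acts on each $\HH(\cP^{\le(a,b)})$ compatibly with restriction.

The locus $a=0$ is $P$. For fixed $a$, the number $b$ is bounded below, and cohomology on an increasing union of open substacks is the inverse limit. So it is enough to prove the following, for a fixed type with $a\ge1$. \emph{If $\theta_1,\dots,\theta_m\in\Sigma_+$ are nondegenerate of weight $a$ and $m>e$, then their iterated cone on local cohomology along the $\cS_n$ vanishes.}

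Step 2: We restrict a correspondence of weight $a$ to the stratum. On $\cS_n\times_\cP\Hk$ we have the composition
\[
Q[-1]\to I|_D\to F_1|_D[-1].
\]
It classifies the induced extension of $Q(D)$ by $F_1$. The complex $I'$ has type $(a,b)$ exactly when this extension is pure, that is, when $Q\to F_1|_D$ is injective. Both sheaves have length $a$, so this means that \eqref{eq:tri} is split over $D$. A splitting is a lift of the extension class to $\RHom(F_1(D),I_2)[2]$, and $I'$ is the extension of $F_1(D)[-1]$ by $I_2$ that it defines. Thus $p_+$ identifies the part of $\cS_n\times_\cP\Hk$ lying over $\cP_{n+a}^{\le(a,b)}$ with $\cS_{n+a}$. The map
\[
s\colon\cS_{n+a}\to\cS_n
\]
induced by $p_-$ pulls back extensions along $F_1\to F_1(D)$.

Step 3: We claim that the restricted correspondence
\[
\omega_{\cS_n}\otimes\Lambda\to s_*(\omega_{\cS_{n+a}}\otimes\Lambda)[2a]
\]
is adjoint to an isomorphism.

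Restricting \eqref{eq:tri} to $D$ gives a map $\rho\colon\cS_n\to\fX^+$ over a map $r\colon\cC\to\fX^0$. Let $z_\pm\colon\fX^0\to\fX^\pm$ be the zero sections. They identify $\fX^0$ with the open substack of $\fX^+\times_\fX\fX^-$ where the subobject maps isomorphically to the quotient. By Step 2, $s$ is the base change of $z_+$ along $\rho$. So up to the twist by $\Lambda$, our map is obtained by applying $\rho^!$ to the map
\[
\psi^+\colon\omega_{\fX^+}\to z_{+*}(\omega_{\fX^0}\otimes\lambda)[2a]
\]
induced by $p_+^!\psi$.

The adjoint of $\psi^+$ is the product of the nowhere vanishing section $\nu$ and the base change map
\[
z_+^*p_+^!\omega_\fX\to z_-^!p_-^*\omega_\fX .
\]
All four stacks are quasi-smooth, and $z_-$ is a base change of $p_+$ up to an open immersion. So the source and target are invertible, and they are isomorphic on the truncation. There the map is given by a function, which comes from the good moduli space $\Sym^{a,d-a}$ (over $Y$). Where the two $0$-cycles are disjoint, $p_-$ is quasi-smooth, and the function does not vanish. The complement has codimension two, so it vanishes nowhere. Hence $\psi^+$ is adjoint to an isomorphism.

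It remains to see that $\rho^!$ preserves this property. Factor $\rho$ as
\[
\cS_n\to\cC\times_{\fX^0}\fX^+\xrightarrow{\ \tilde r\ }\fX^+ .
\]
The first map has tangent complex $\RHom(F_1,I_2(-D))[2]$. It is quasi-smooth, so its $!$-pullback is a twist of the ordinary one. For $\tilde r$, let $h\colon\fX^+\to\fX^0$ be the projection. After tensoring with an invertible sheaf, $\psi^+$ is the unit $h^*\cO\to z_{+*}z_+^*h^*\cO$. As $h$ is quasi-smooth, $\tilde r^!h^*=h^*r^!$. As $hz_+=\id$, the functor $\tilde r^!$ takes this unit to the unit $h^*r^!\cO\to z_{+*}z_+^*h^*r^!\cO$. This proves the claim.

Step 4: Let $D_l$ be the divisor of $\theta_l$. For $\sigma\subset\{1,\dots,m\}$, put $D_\sigma=\sum_{l\in\sigma}D_l$ and
\[
N_\sigma=\RHom(I_2,F_1(D_\sigma)),\qquad N'_\sigma=\RHom(I_2,F_1(D_\sigma)\otimes K_X).
\]
Each weight space of the iterated cone is the total cone of a cube, whose vertex $\sigma$ is local cohomology along $\cS_{n+a|\sigma|}$. By Step 2, we may view this stratum as the stack over $\cC$ of extensions of $F_1(D_\sigma)[-1]$ by $I_2$. Its normal complex is $N_\sigma$.

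It suffices to prove the vanishing over each quasi-compact open substack of $\cC$. There the graded pieces in Lemma \ref{lem:fil} are uniformly bounded below, so cohomology commutes with the colimit, and we may pass to the associated graded cube.

By Lemma \ref{lem:lin}, $\omega_{\cS_n}\otimes\Lambda$ is the pullback of a complex $\sW$ on $\cC$, which is $\omega_\cC$ tensored with an invertible sheaf. Let $\beta_1$ be the class of $F_1$. The Euler pairing of two one dimensional sheaves is zero, so $N'_\emptyset$ has rank $\chi(F_1\otimes K_X)$. The weight of $\sW$ for the scaling of $F_1$ is therefore
\[
\chi(F_1\otimes L_1)-\chi(F_1\otimes K_X)=-L_2\cdot\beta_1 .
\]
By Step 3, every edge of the cube of sheaves $\omega\otimes\Lambda$ on the strata is adjoint to an isomorphism. So the whole cube is the pullback of $\sW$. Pushing forward to $\cC$, the associated graded cube becomes
\[
\sigma\longmapsto\bigoplus_{i,j\ge0}\sW\otimes\Sym^i(N_\sigma)\otimes\Sym^j(N'_\sigma[1]),
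\]
with maps induced by the inclusions among the sheaves $F_1(D_\sigma)$.

Both $N_\sigma$ and $N'_\sigma$ have weight one. So only the summands with $i+j=L_2\cdot\beta_1$ have cohomology, and for these $i+j<m$. Since the $D_l$ are separated,
\[
F_1(D_\sigma)/F_1=\bigoplus_{l\in\sigma}F_1(D_l)/F_1 .
\]
Hence the cube $\sigma\mapsto N_\sigma^{\otimes i}\otimes N'_\sigma[1]^{\otimes j}$ has a finite filtration in which each graded piece involves at most $i+j$ of the indices $l$. Such a piece is constant in the direction of a missing index, so its total cone vanishes. Symmetric powers are summands of tensor powers, and the theorem follows.
\end{proof}

\begin{cor}\label{cor:bdd}
If $\Sigma$ is sufficient, then
\[
\HH(P)/\Sigma\simeq\HH(\cP)/\Sigma\simeq\HH(P^\vee)/\Sigma ,
\]
and this complex has only finitely many nonzero weight spaces.
\end{cor}

\begin{proof}
The weights are bounded below on the left and bounded above on the right.
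\end{proof}

\begin{rmk}
The stack $\cC$ need not be quasi-smooth. All we used about $\omega_\cC$ is its weight. This is why no hypothesis on $K_X$ is needed.
\end{rmk}

\section{A Sheaf of Membranes}\label{s3}

A sufficient set is defined only near a given cycle, and it is not $T$-invariant. We construct $\sM$ locally, then show that it is independent of all choices.

\subsection{Local construction}
Let $\Sigma$ be sufficient. Write $\Sigma^N$ for the set of $N$-th powers of its members, and put
\[
M_\Sigma=\varprojlim_N\ \HH(\cP)/\Sigma^N ,
\]
the homotopy limit being taken in each weight. By Corollary \ref{cor:bdd}, we may replace $\cP$ by $P$ or $P^\vee$ here. Let $\sM_\Sigma$ be the sum of the cohomology sheaves of $M_\Sigma$. No chart enters this definition. Choosing one, with divisors separated from $\Sigma$, makes $\sM_\Sigma$ a module over $\cO_V[\Sigma]$.

\begin{prop}\label{prop:loc}
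\begin{enumerate}
\item $\sM_\Sigma$ is quasi-coherent and finitely generated over $\cO_V[\Sigma]$. Its formation commutes with smooth change of base.
\item There are spectral sequences, starting from local cohomology,
\begin{equation}\label{eq:ss}
E_2=H^\bullet_{(\Sigma_-)}(\sM_\Sigma)\Rightarrow\sH(P),\qquad
E_2=H^\bullet_{(\Sigma_+)}(\sM_\Sigma)\Rightarrow\sH(P^\vee).
\end{equation}
\item If $\Sigma'\supset\Sigma$ is separated, then $\sM_\Sigma\to\sM_{\Sigma'}$ is an isomorphism. The ideals $(\Sigma_\pm)$ and $(\Sigma'_\pm)$ cut out the same subset of its support, and the spectral sequences agree from $E_2$ on.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Corollary \ref{cor:bdd}, the total cohomology of $\HH(P)/\Sigma$ is coherent. Say it lies in levels at least $b$. The fiber of $\HH(P)/\Sigma^{N+1}\to\HH(P)/\Sigma^N$ is a finite extension of copies of $\HH(P)/\Sigma$, shifted by monomials of degree at least $N$. So its cohomology lies in levels at least $b+N$. The limit therefore stabilizes in each level. This shows that $\sM_\Sigma$ is quasi-coherent, commutes with flat base change, and has levels bounded below.

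We have $M_\Sigma/\Sigma=\HH(P)/\Sigma$. For any module $C$ and operator $\theta$, the quotient $H^\bullet(C)/\theta H^\bullet(C)$ embeds in $H^\bullet(C/\theta)$. Every operator raises the level. By induction and the graded Nakayama lemma, the cohomology of $M_\Sigma/\Sigma_0$ is finitely generated over $\cO_V[\Sigma\setminus\Sigma_0]$ for each $\Sigma_0\subset\Sigma$. Take $\Sigma_0=\emptyset$.

(2) Let $C$ be the cone of $\HH(P)\to M_\Sigma$. By the case $\Sigma_0=\Sigma_-$ above, the weights of $C/\Sigma_-$ are bounded below. Its lowest nonzero weight space would survive in $C/\Sigma=0$, so $C/\Sigma_-=0$. Hence $C$ has no local cohomology along $(\Sigma_-)$. The operators in $\Sigma_-$ are locally nilpotent on $\sH(P)$, so
\[
\HH(P)=R\Gamma_{(\Sigma_-)}\HH(P)=R\Gamma_{(\Sigma_-)}M_\Sigma .
\]
The extended \v Cech complex of $\Sigma_-$ gives the first spectral sequence. The second is symmetric.

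(3) The levels of $M_\Sigma$ are bounded below, so it is already complete for the new operators. The weights of $\sM_\Sigma/(\Sigma_-)\sM_\Sigma$ are bounded below, so any new operator of negative weight is nilpotent on this finitely generated module. The case of $\Sigma_+$ is symmetric. The natural maps of \v Cech complexes are then isomorphisms on $E_2$.
\end{proof}

\subsection{Gluing}

\begin{lem}\label{lem:chart}
The $\cO_V$-module structures on $\sM_\Sigma$, $\sH(P)$ and $\sH(P^\vee)$ do not depend on the chart. If $D_\delta$ is admissible and separated from $\Sigma$, the function $\Nm_{D_\delta}(\ell/\ell')$ acts on them as $\Ch(\delta,\ell)/\Ch(\delta,\ell')$.
\end{lem}

\begin{proof}
We treat $\sM_\Sigma$, the other cases being easier. Given two charts, choose a sufficient set $\Sigma'$ separated from $\Sigma$ and from both of them, and use the module structure of the first. By Proposition \ref{prop:loc}, $\sM_\Sigma=\sM_{\Sigma\cup\Sigma'}=\sM_{\Sigma'}$.

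Let $(\delta,\ell)$ vary in $W\times W$. The function $u(\delta,\ell)$ of the first chart acts on the pullback of this sheaf wherever $D_\delta$ is admissible and separated from $\Sigma$ or from $\Sigma'$, and the two actions agree on the overlap. The remaining locus has fiberwise codimension at least two, since there $D_\delta$ is inadmissible or passes through a point of each of two disjoint finite sets. By Hartogs, $u$ acts as a form of bidegree $(d,d)$ whose coefficients are endomorphisms of $\sM_\Sigma$. It agrees with $\Ch(\delta,\ell)/\Ch(\delta_0,\ell_0)$ at the pairs $(\delta_i,\ell_i)$, hence everywhere. This gives the statement on norms.

The function $u'$ of the second chart is $u$ times a unit, which is independent of $\ell$ and homogeneous of degree zero in $\delta$. By the same argument this unit acts independently of $\delta$. Its action is determined by $u'(\delta_0',\ell_0')=1$. So $u'$ acts as $\Ch(\delta,\ell)/\Ch(\delta_0',\ell_0')$, and the two module structures agree.
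\end{proof}

Let $\Sigma_1,\Sigma_2$ be sufficient near a point of $V$. Choose a sufficient $\Sigma$ separated from each of them. Near that point we get $\cO_V$-linear isomorphisms
\[
\sM_{\Sigma_1}\simeq\sM_{\Sigma_1\cup\Sigma}\simeq\sM_\Sigma\simeq\sM_{\Sigma_2\cup\Sigma}\simeq\sM_{\Sigma_2}.
\]
If $\Sigma'$ is another choice, separated from $\Sigma$, then $\Sigma$, $\Sigma\cup\Sigma'$ and $\Sigma'$ give the same composition. Any two choices are separated from a third. So the composition is canonical, and it satisfies the cocycle condition.

The sheaves $\sM_\Sigma$ therefore glue to a quasi-coherent sheaf $\sM$ on $\Pi$, graded by weight and degree and supported on $\Chow(X)$. The spectral sequences \eqref{eq:ss} glue in the same way.

Over $S=T$, the translate of a constant sufficient set is again sufficient. The canonical isomorphisms then identify the two pullbacks of $\sM$ to $\Pi\times T$, and taking $S=T\times T$ gives the cocycle condition. So $\sM$ and the spectral sequences are $T$-equivariant.

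\subsection{The module structure}
Any operator over a base $V$ acts $\cO_V$-linearly on the pullback of $\sM$. To define the action, choose $\Sigma$ and a chart separated from its divisor. By Proposition \ref{prop:loc} (3), the result depends only on $(D,\nu)$.

\begin{lem}\label{lem:all}
Any two operators commute on $\sM$.
\end{lem}

\begin{proof}
Let each of the two divisors vary independently in an \'etale neighborhood in $|A|$, and extend $Y$ and $\nu$ to these families. The divisors are separated on a fiberwise dense open subset. The commutator vanishes there by Proposition \ref{prop:comm}, hence everywhere. Now restrict to the original divisors.
\end{proof}

For $\delta,\ell\in W$, $y\in W_2$ and $0\le k\le d$, put
\[
\Phi_k(\delta,\ell,y)=\Ch(\delta,\ell')\cdot\theta_\nu,\qquad
\nu=\frac{y^{(k)}\boxtimes\ell^{(d-k)}}{\ell'^{(d)}} .
\]
Here the divisor is $D_\delta$, and $\ell'\in W$ is nonzero on its intersection with the cycle. By Lemma \ref{lem:chart} and linearity in $\nu$, this map $\sM\to\sM\otimes\cO_\Pi(1)$ does not depend on $\ell'$, and $\Phi_0=\Ch(\delta,\ell)$. It is defined wherever $D_\delta$ is admissible. By Hartogs it is a polynomial in $(\delta,\ell,y)$, of degree $(d,d-k,k)$. We define $\Phi_{-k}$ in the same way, with $y\in W_1$.

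Let $\bE\to\Pi$ be the vector bundle whose fiber over a form $\Ch$ consists of pairs $(\Phi^1,\Phi^2)$, where $\Phi^i$ is a form of bidegree $(d,d)$ on $W\times(W\oplus W_i)$ restricting to $\Ch$ at $y=0$. The three forms are taken up to a common scalar. The zero section is $\Phi^1=\Phi^2=\Ch$, and $\bE=\bE_1\oplus\bE_2$.

By Lemma \ref{lem:all}, the formulas
\[
\Phi^1=\sum_{k=0}^d\Phi_{-k},\qquad\Phi^2=\sum_{k=0}^d\Phi_k
\]
make $\sM$ a quasi-coherent sheaf on $\bE$. It is $\bT$-equivariant, with $q$ acting by $q^n$ in weight $n$. General values of the $\Phi_{\pm k}$ form a sufficient set, so $\sM$ is coherent by Proposition \ref{prop:loc} (1). By part (3), the spectral sequences become
\begin{equation}\label{eq:ss2}
H^\bullet_{\bE_2}(\sM)\Rightarrow\sH(P),\qquad H^\bullet_{\bE_1}(\sM)\Rightarrow\sH(P^\vee),
\end{equation}
where the local cohomology sheaves are pushed forward to $\Pi$. The operators have even degree. We give the part of $\sM$ of degree $j$ the parity $j+L_2\cdot\beta$.

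\subsection{Support}
Sections in $W\oplus W_i$ embed $Y_i$ in a projective space. A cycle $c_i$ on $Y_i$ with pushforward $c$ has Chow coordinates
\begin{equation}\label{eq:chow}
\Phi^i(\delta,\ell,y)=\Ch_{c_i}(\delta,\ell+y)=\Ch_c(\delta,\ell)\prod_{x\in c_i\cdot D_\delta}\Bigl(1+\frac{y}{\ell}(x)\Bigr).
\end{equation}
These determine $c_i$, so they embed $\Omega$ equivariantly in $\bE$. Cycles lying in $X$ correspond to the zero section.

\begin{prop}\label{prop:supp}
The support of $\sM$ is contained in $\Omega$.
\end{prop}

\begin{proof}
Let $(\Phi^1,\Phi^2)$ be a closed point of the support, lying over a cycle $c$. We show that $\Phi^2$ has the form \eqref{eq:chow}. The case of $\Phi^1$ is the same.

Step 1: Take $\delta$ general, so that $c\cdot D_\delta=\sum m_xx$, where $m_x$ is the multiplicity of the component through $x$. On an \'etale neighborhood of $c$, the $0$-cycle splits into one part for each $x$. By Lemma \ref{lem:all}, the operators attached to these parts act on the fiber of $\sM$ at our point, and they have a common eigenvector. Taking eigenvalues in Proposition \ref{prop:comm} (2), we get
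\[
\Phi^2(\delta,\ell,y)=\mathrm{const}\cdot\prod_x\varphi_x(\ell,y),\qquad\varphi_x(\ell,0)=\ell(x)^{m_x},
\]
where $\varphi_x$ is a form of degree $m_x$ on $W\oplus W_2$.

By Lemma \ref{lem:chart}, the maximal ideal of $c\cdot D_\delta$ in $\Sym^dD_\delta$ acts by zero on the fiber. So an operator $\theta_\nu$ acts there through the restriction of $\nu$ to the fiber over $c\cdot D_\delta$. By the choice of $N_0$, the form $\varphi_x$ depends only on $\ell$ and $y$ modulo $(\delta,\mathfrak m_x^{N_0})$.

Step 2: Let $C$ be the normalization of a component of $c$, of multiplicity $m$. Let $B\to C$ be the projective bundle of pairs $(x,[\delta])$ with $\delta(x)=0$. At a general point of $B$, the form $\varphi_x$ is the only factor of $\Phi^2(\delta,\cdot,\cdot)$ restricting to $\ell(x)^m$ at $y=0$. So it is a rational function on $B$, with values in a vector bundle pulled back from $C$.

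Along any prime divisor of $B$, a rescaling of $\varphi_x$ specializes to a factor of $\Phi^2(\delta,\cdot,\cdot)$. This factor is nonzero at $y=0$, because $\Ch_c(\delta,\cdot)$ vanishes only in codimension at least two. So $\varphi_x$ has no pole. It is therefore constant on the fibers of $B\to C$, that is, independent of $\delta$.

Step 3: Apply Step 1 to three general divisors through a general $x\in C$. Their equations generate $\mathfrak m_x$. Since $W$ and $W_2$ surject onto $\cO_X/\mathfrak m_x^{N_0}$, the form $\varphi_x$ depends only on the values $\ell(x)$ and $y(x)$. Hence
\[
\varphi_x=\sum_{k=0}^ms_k(x)\,y(x)^k\,\ell(x)^{m-k},\qquad s_k\in H^0(C,L_2^k),\quad s_0=1 .
\]
The equation $\sum(-1)^ks_k\eta^{m-k}=0$, where $\eta$ is the tautological section, defines a cycle of degree $m$ over $C$ in the total space of $L_2|_C$. Let $c_2$ be the sum of the images of these cycles in $Y_2$. Then \eqref{eq:chow} holds for general $\delta$, hence for all $\delta$.
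\end{proof}

\section{A Rationality Theorem}\label{s4}

We allow $X$ to be quasi-projective again, and restrict $\bE$ and $\sM$ over $\Chow(X)$.

\subsection{Proofs of the main theorems}
For a $\bT$-equivariant coherent sheaf $\sG$ on $\bE$, the sheaves $H^p_{\bE_2}(\sG)$ have coherent weight spaces, and their weights are bounded below. This is clear for the structure sheaf of $\bE$ over $\Pi$, and follows in general from local free resolutions. So
\[
\mathrm{loc}_0[\sG]=\sum_p(-1)^p[H^p_{\bE_2}(\sG)]\ \in\ K_0^T(\Chow(X))((q))
\]
is defined. The map $\mathrm{loc}_0$ is linear over the representation ring of $\bT$, and it is the identity on classes coming from the zero section. Using $\bE_1$ we get a map $\mathrm{loc}_\infty$ to series in $q^{-1}$, with the same properties. These are the two expansions of the localization to the zero section.

\begin{proof}[Proof of Theorem \ref{thm:B}]
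The Postnikov filtration of $\cO_{P_n}$ and \eqref{eq:omega} give
\[
\sum_{n,j}(-1)^jq^n[\sH^j(P)_n]=(-1)^{L_2\cdot\beta}\,\ZZ_{L_1,L_2}(q).
\]
The $E_2$ pages of \eqref{eq:ss2} are coherent in each weight. So $\mathrm{loc}_0[\sM]=\ZZ_{L_1,L_2}(q)$. The statement on the support is Proposition \ref{prop:supp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The same computation for $P^\vee$, transported to $P$ by duality, gives
\[
\mathrm{loc}_\infty[\sM]=(-q)^{-K_X\cdot\beta}\,\ZZ_{L_2,L_1}(q^{-1}).
\]
Let $U$ be the complement of the zero section in the support of $\sM$. It has no $\bC^*_q$-fixed point. If $g$ is as in (3), it has no $g$-fixed point either, by Proposition \ref{prop:supp}.

As in the proof of the concentration theorem (\cite{Th}), $U$ has a finite stratification by varieties $(\bT/\bT')\times U'$, with trivial action on $U'$. The equivariant $K_0$ group of such a stratum is killed by $1-\chi$, for every character $\chi$ of $\bT/\bT'$. We can choose $\chi=q^kw$ with $k>0$. In case (3) we can also require $\chi(g)\ne1$, since a group is not the union of two proper subgroups.

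Let $f$ be the product of the factors $1-\chi$. By the localization sequence, $f[\sM]$ comes from a class $\gamma\in K_0^T(\Chow(X))[q^{\pm1}]$ on the zero section. Then
\[
f\cdot\mathrm{loc}_0[\sM]=\gamma=f\cdot\mathrm{loc}_\infty[\sM],
\]
which proves (1), (2) and (3). In case (4), $U$ is empty and $f=1$.
\end{proof}

\begin{rmk}
In case (4), \eqref{eq:ss2} gives isomorphisms of sheaves $\sH(P)\simeq\sM\simeq\sH(P^\vee)$. So for $n\gg0$ each direct image $R^j\pi_*(\omega_{P_n}\otimes\Lambda)$ vanishes, and the functional equation holds for the individual cohomology sheaves.
\end{rmk}

\subsection{The symmetrized virtual structure sheaf}\label{ss:NO}
Up to a monomial depending on $\beta$, the integrand of \cite{NO} is
\[
(-q)^n\,\cO^\vir\otimes\bigl(K^\vir\otimes\det R\Gamma(F\otimes(L_1-L_2))\bigr)^{1/2}.
\]
When $\Chow(X)^T$ is proper, its Euler characteristic is defined by virtual localization (\cite[Section 3]{Qu}) and virtual Riemann-Roch (\cite{FG}). It is a rational function of the square roots of the characters of $T$.

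\begin{cor}
If $\Chow(X)^T$ is proper, Theorem \ref{thm:A} holds for the generating series of these Euler characteristics, with the same denominators $f$.
\end{cor}

\begin{proof}
The integrand is ours tensored with $\Xi^{-1/2}$, where
\[
\Xi=K^\vir\otimes\det R\Gamma(F\otimes(L_1+L_2)).
\]
By Grothendieck-Riemann-Roch,
\[
c_1(\Xi)=\int_X\ch_2(F)\bigl(\ch_2(F)-c_1(L_1)c_1(L_2)\bigr)
\]
in equivariant cohomology. The class $\ch_2(F)$ is the pullback of the class of the universal cycle on $\Chow(X)\times X$. Indeed, both are classes of degree four supported on a family of curves, and such a class is determined by its multiplicities on the fibers. So $c_1(\Xi)=\pi^*\xi$ for a class $\xi\in H^2_T(\Chow(X))$, which is independent of $n$ and symmetric in $L_1,L_2$.

The series is therefore obtained from $\ZZ_{L_1,L_2}$ by localizing each coefficient to $\Chow(X)^T$, applying Riemann-Roch, and integrating against $e^{-\xi/2}$. This operation is linear over the representation ring of $T$.
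\end{proof}

\subsection{Descendents}
On $\cP\times X^r$, let $I_i$ be the universal complex evaluated at the $i$-th point $x_i$. Let $\sG$ be a tensor product of Schur functors of the complexes $I_i$ and $I_i^\vee$.

\begin{thm}\label{thm:desc}
The series
\[
\sum_n(-q)^n(\pi\times\id)_*\bigl(\cO^\vir\otimes K^\vir\otimes\det R\Gamma(F\otimes L_1)\otimes\sG\bigr)
\]
in $K_0^T(\Chow(X)\times X^r)((q))$ satisfies (1) and (2) of Theorem \ref{thm:A}, where in (2) each $I_i$ is exchanged with $I_i^\vee$.
\end{thm}

\begin{proof}
We may assume $X$ is projective. Include $X^r$ in the parameter space $S$, replace $\Lambda$ by $\Lambda\otimes\sG$, and require the divisors of operators to avoid the points $x_i$. Then $\sG$ is unchanged by the modifications, so the operators act as before. Two arguments need adjusting.

In Step 4 of Theorem \ref{thm:van}, the triangle \eqref{eq:tri} induces a finite filtration of $\sG$, compatible with the cube. Its graded pieces are pulled back from $\cC$ and have weights at least $-r'$, where $r'$ is the total degree of the Schur functors. So the theorem holds with $e+r'$ in place of $e$. The construction of $\sM$, now on $\Pi\times X^r$, is unchanged, since the divisors of a chart need not avoid the $x_i$.

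The maps $\Phi_k$ may now have poles along $\prod\delta(x_i)=0$. Locally, $\sM$ is finitely generated over a sufficient set, and $\Phi_k$ commutes with that set. So the order of the pole is bounded by its order on finitely many generators. After multiplying by a power of $\prod\delta(x_i)$, the coefficients of the $\Phi_k$ with $k\ne0$ again make $\sM$ a coherent sheaf on an equivariant vector bundle $\bE_1\oplus\bE_2$ over $\Pi\times X^r$. The proof of (1) and (2) applies to this sheaf.
\end{proof}

Tensoring with $\gamma_1\boxtimes\dots\boxtimes\gamma_r$ and pushing forward along a compactification of $X^r$, we get rationality with insertions $\bigotimes R\Gamma(F\otimes\gamma_i)$, for all $\gamma_i\in K_0^T(X)$.

\end{document}
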